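\documentclass{amsart}
\usepackage{amssymb}
\title[Curves with multiple points]{Generating functions for curves with multiple points on Abelian and other surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}
\renewcommand{\P}{\mathbf{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\pf}{\noindent{\sc Proof: }}

\begin{document}
\begin{abstract}
Bryan and Leung showed that the curves in a primitive class on an Abelian surface which pass through generic points are counted by quasi-modular forms. We extend their formulas to curves with arbitrary prescribed multiplicities at the points. A point of multiplicity $m$ contributes an explicit quasi-modular factor $H_m$. For sufficiently ample linear systems we then extend their fixed linear system formula, in closed form, to every smooth projective surface. In particular we determine the two power series $B_1$ and $B_2$ left undetermined in the G\"ottsche--Yau--Zaslow formula. The proof applies Lagrange inversion to floor diagrams, which leads to the equations satisfied by the poles of a Korteweg--de Vries potential.
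\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complex Abelian surface and let $C$ be a primitive curve class with $C\cdot C=2d$. Curves of genus $g$ in this class have $g$ moduli, and a point of multiplicity $m$ at a given position is expected to remove $m$ of them. Fix $k\ge0$ points, together with $r\ge 0$ further points $p_1,\dots,p_r$ and multiplicities $\m=(m_1,\dots,m_r)$. Put $|\m|=\sum m_i$. We consider curves which pass through the first $k$ points and have multiplicity $m_i$ at $p_i$. Let $N_d(k,\m)$ be the number of such curves of genus $k+|\m|$ in the class $C$. Let $N_d^{FLS}(k,\m)$ be the number of genus $k+|\m|+2$ in a fixed linear system. Both are defined in Section~\ref{sec:abelian} as reduced Gromov--Witten invariants of the blow-up of $X$ at the $p_i$.

Write $D=q\frac{d}{dq}$ and $G_2=-\frac1{24}+\sum_{l,w\ge1}wq^{lw}$. Define $P_j\in q\Q[[q]]$ by $P_1=DG_2$ and
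\begin{equation}\label{eq:rec}
(2j+1)\,DP_{j+1}=\Bigl(\frac{j^3}{4}+6jG_2\Bigr)DP_j-\sum_{i=1}^{j-1}i(2j-i)\,P_i\,DP_{j-i},
\end{equation}
and define $H_m$ by
\begin{equation}\label{eq:H}
\sum_{m\ge0}H_mt^m=\exp\Bigl(\sum_{j\ge1}(-1)^{j-1}P_j\frac{t^j}{j}\Bigr).
\end{equation}

\begin{thm}[Main theorem]\label{thm:main}
Each $H_m$ is a sum of quasi-modular forms of weight at most $4m$. For all $k$ and $\m$,
\begin{align*}
\sum_{d\ge0}N_d(k,\m)\,q^d&=\frac{D\bigl((DG_2)^kH_{m_1}\cdots H_{m_r}\bigr)}{D^2G_2},\\
\sum_{d\ge0}N^{FLS}_d(k,\m)\,q^d&=(DG_2)^kH_{m_1}\cdots H_{m_r}\,D^2G_2,
\end{align*}
and both series lie in the ring of quasi-modular forms.
\end{thm}

For $r=0$ the right hand sides are $g(DG_2)^{g-1}$ and $(DG_2)^{g-2}D^2G_2$. This case is the main theorem of Bryan and Leung \cite{BL}, which we use in the proof.

A blown-up Abelian surface has non-trivial canonical class, and our calculation gives enough information to treat any canonical class. Let $S$ be a smooth projective surface with canonical class $K$, let $L$ be a line bundle, and let $p_1,\dots,p_r\in S$ be distinct. Take a generic $n$-dimensional subsystem of $|L-\sum m_ip_i|$. Let $t_n(S,L;\m)$ be the number of its members with an ordinary $m_i$-fold point at each $p_i$ and exactly $n$ other singular points, all nodes. We call $L$ {\em sufficiently ample} if it is $\ell$-very ample with $\ell$ large in terms of $n$ and $\m$. When $r=0$ one may take $\ell=n$ in the next theorem. Put $\mu=\sum\binom{m_i+1}{2}$ and $\Delta=q\prod_{j\ge1}(1-q^j)^{24}$.

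\begin{thm}\label{thm:all}
Let $L$ be sufficiently ample and put $k=\chi(L)-1-\mu-n$. Then $t_n(S,L;\m)$ is the coefficient of $q^{(L^2-LK)/2}$ in
$$
(DG_2)^kH_{m_1}\cdots H_{m_r}\,D^2G_2\cdot\frac{B_1^{K^2}B_2^{LK}}{(\Delta\,D^2G_2)^{\chi(\O_S)/2}},
$$
where $B_1,B_2\in1+q\Q[[q]]$ are given by
\begin{align}
\log B_2&=\frac12\CT_z\log\sum_{l,w\ge1}w^3\Bigl(\frac{z^{l/2}-z^{-l/2}}{z^{1/2}-z^{-1/2}}\Bigr)^2q^{lw-1},\label{eq:B2}\\
D\log B_1&=\frac{9\,(DG_2)^2}{2\,D^2G_2}-3G_2-\frac12\Bigl(D\log B_2+\frac12\Bigr)^2.\label{eq:B1}
\end{align}
Here the logarithm is expanded in $q$, and $\CT_z$ takes the constant term in $z$.
\end{thm}

The first terms of these series are
\begin{align*}
H_1&=q+6q^2+12q^3+28q^4+\cdots,& B_1&=1-q-5q^2+39q^3-345q^4+\cdots,\\
H_2&=q^3+11q^4+45q^5+150q^6+\cdots,& B_2&=1+5q+2q^2+35q^3-140q^4+\cdots,\\
H_3&=q^6+16q^7+102q^8+\cdots.
\end{align*}
Those of $B_1$ and $B_2$ agree with the values G\"ottsche computed from the Caporaso--Harris recursion \cite{Go}. As another check, Theorem~\ref{thm:main} gives $N_d(0,(2))=(d-1)\sum_{w|d}w$. This is as it should be: on a generic $X$ there are $\sum_{w|d}w$ curves of genus 2 up to translation, each with $d-1$ nodes.

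The theorem of \cite{BL} has been extended to Hodge and descendent insertions by Bryan, Oberdieck, Pandharipande and Yin \cite{BOPY}, and to imprimitive classes by Blomme \cite{Bl} and Blomme--Carocci \cite{BC}. For arbitrary surfaces and $r=0$, the shape of the formula in Theorem~\ref{thm:all} was conjectured by G\"ottsche \cite{Go} and proved by Tzeng \cite{Tz}; see also Kool--Shende--Thomas \cite{KST}. These papers leave $B_1$ and $B_2$ undetermined. Liu and Osserman \cite{LO}, building on \cite{BCK,Liu}, expressed their coefficients as sums over graphs. To our knowledge no closed formula was known. Universality for curves with other singularities, at unassigned positions, is due to Li--Tzeng \cite{LT} and Rennemo \cite{Re}. G\"ottsche and Kikwai \cite{GK} conjectured from computations on toric surfaces that an assigned multiple point contributes a universal quasi-modular factor, and they proposed formulas for small $m$. Our theorems prove the existence and quasi-modularity of this factor for all $m$. We do not treat the refined invariants also considered in \cite{GK}.

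In Section~\ref{sec:universal} we reduce Theorem~\ref{thm:all} to the case of $\P^1\times\P^1$. In Section~\ref{sec:floor} we express that case through one sequence of power series $\lambda_1,\lambda_2,\dots$ and prove Equation~\eqref{eq:B2}. In Section~\ref{sec:kdv} we compute the symmetric functions of the $\lambda_j$ and finish the proof of Theorem~\ref{thm:all}. Section~\ref{sec:abelian} proves the main theorem. The appendix proves a factorization theorem stated in Section~\ref{sec:universal}.

\section{Multiple points and universal series}\label{sec:universal}

We first write $t_n$ as an integral, following \cite[\S5]{Go}. Let $J$ be a finite set of labels, consisting of some of the $p_i$ and some {\em free} labels. A configuration assigns a point $x_j\in S$ to each $j\in J$, with $x_j=p_i$ for the label $p_i$. If these points are distinct and $J'\subset J$, let $Z_{J'}$ be the subscheme supported on $\{x_j:j\in J'\}$ with ideal $\mathfrak m_{x_j}^2$ at a free label and $\mathfrak m_{p_i}^{m_i}$ at $p_i$.

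Let $Y_J$ be the closure of the graph of the map $(x_j)\mapsto(Z_{J'})_{J'\subset J}$ to a product of Hilbert schemes. Let $\V_J$ be the bundle on $Y_J$ with fiber $H^0(L|_{Z_J})$. Taking $J$ to consist of all the $p_i$ and $n$ free labels, we define for every $L$
$$
t_n(S,L;\m)=\frac1{n!}\int_{Y_J}c(\V_J),\qquad \mathcal Z(S,L;\m)=\sum_{n\ge0}t_n(S,L;\m)\,x^{n+\mu}.
$$
We omit $\m$ when $r=0$.

\begin{lemma}\label{lem:enum}
For sufficiently ample $L$ this agrees with the count in the introduction.
\end{lemma}
\pf The kernel $\V'$ of the restriction from $Z_J$ to $Z_{\{p_1,\dots,p_r\}}$ has rank $3n$ and the same Chern classes as $\V_J$. It is generated by $H^0(L\otimes\prod\mathfrak m_{p_i}^{m_i})$. By Kleiman transversality, $n+1$ generic sections become dependent at exactly $\int c_{2n}(\V')$ points of $Y_J$. All of these are configurations of distinct points, and the rank drops there by one. So the integral counts curves in a generic $\P^n$ with $n$ ordered singular points away from the $p_i$.

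Since $L$ separates the relevant jets, such curves form a locus of codimension $n$. A further singular point, a singularity worse than a node, or a non-ordinary or higher multiple point at some $p_i$ raises the codimension. So none of these occurs.\qed

\smallskip
The locus of curves being counted is smooth, with tangent space given by the sections vanishing at the nodes, and $t_n$ is its degree. By generic smoothness we may also take the $\P^n$ to be cut out by generic points of $S$.

From now on we put
$$x=DG_2=q+6q^2+\cdots,$$
so that $\Q[[x]]=\Q[[q]]$.

\begin{thm}[\cite{Tz,KST}]\label{thm:GYZ}
There are universal series $B_1,B_2\in1+q\Q[[q]]$ such that, if $L$ is $n$-very ample, the number of $n$-nodal curves in a generic $\P^n\subset|L|$ is the coefficient of $x^n$ in
$$
(x/q)^{\chi(L)}B_1^{K^2}B_2^{LK}\,(\Delta\,D^2G_2/q^2)^{-\chi(\O_S)/2}.
$$
\end{thm}

We take this as the definition of $B_1$ and $B_2$.

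\begin{thm}\label{thm:factor}
There are series $h_m\in\Q[[x]]$, depending only on $m$, such that
$$\mathcal Z(S,L;\m)=h_{m_1}\cdots h_{m_r}\,\mathcal Z(S,L).$$
\end{thm}

The proof is in the appendix. By the change of variables formula for residues, the coefficient of $x^j$ in a series $F$ is the coefficient of $q^0$ in $Fx^{-j-1}D^2G_2$. So Theorem~\ref{thm:all} will follow once we prove $h_m=H_m$ and Equations~\eqref{eq:B2} and~\eqref{eq:B1}.

\section{Floor diagrams and the formula for $B_2$}\label{sec:floor}

Let $Q$ be the rectangle $[0,b]\times[0,a]$ with the standard triangle of side $m$ removed at the origin. Let $\mathcal Z_{a,b,m}$ be the series $\mathcal Z$ for $\O(a,b)$ on $\P^1\times\P^1$, with one $m$-fold point at the corresponding torus fixed point. For fixed $n,m$ and large $a,b$, the curves counted by $t_n$ are the $n$-nodal curves with Newton polygon $Q$. Indeed, by the dimension count of Lemma~\ref{lem:enum}, their nodes lie in the torus and no vertex coefficient vanishes.

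We recall the floor diagram formula for these numbers. There are floors $1,\dots,a$ and gaps $0,\dots,a$, where gap $c$ lies above floor $c$ and below floor $c+1$. An {\em edge} is a triple $(i,j,w)$ with $0\le i<j\le a+1$ and weight $w\ge1$, where $w=1$ if $i=0$ or $j=a+1$. It {\em crosses} the gaps $i,\dots,j-1$. A {\em marked floor diagram} consists of:
\begin{enumerate}
\item a subset $I\subset\{1,\dots,a\}$ of size $m$, namely the floors with an end dual to the slanted side of $Q$;
\item for each gap, a finite sequence of edges crossing it, namely the edges whose marked point lies in that gap.
\end{enumerate}
We require that for each $c$ the edges crossing gap $c$, taken from all the sequences, have total weight $b-\#\{i\in I:i>c\}$. The multiplicity of a diagram is the product of $w^2$ over its edges.

\begin{thm}[\cite{Mi,BM}; see \cite{AB} for reducible curves]\label{thm:floor}
The number of $n$-nodal curves with Newton polygon $Q$ through the appropriate number of generic points is the sum of the multiplicities of the marked floor diagrams with $(a+1)b-\binom{m+1}2-n$ edges.
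\end{thm}

Introduce variables $u=(u_0,\dots,u_a)$ and put $\lambda_j=x^ju_0\cdots u_{j-1}$, with $\lambda_0=1$. For each gap $c$ put
$$
f_c=\frac1x\sum_{(i,j,w)\text{ crossing }c}w^2(\lambda_j/\lambda_i)^w=u_c+x\,g_c,\qquad g_c\in\Q[u][[x]].
$$
The equations $f_0=\dots=f_a=1$ have a unique solution with $u_c\in1+x\Q[[x]]$. Let $M$ be the matrix with entries
\begin{equation}\label{eq:M}
M_{cc'}=u_{c'}\frac{\partial f_c}{\partial u_{c'}}=\frac1x\sum_{(i,j,w)\text{ crossing }c\text{ and }c'}w^3(\lambda_j/\lambda_i)^w .
\end{equation}
We fix an arbitrary $N$ and write $\equiv$ for congruence modulo $q^N$. Let $e_m$ denote the $m$th elementary symmetric function.

\begin{prop}\label{prop:good}
If $a$ and $b$ are large in terms of $m$ and $N$, then
$$
\mathcal Z_{a,b,m}\equiv\frac{e_m(\lambda_1,\dots,\lambda_a)}{(u_0\cdots u_a)^b\,\det M},
$$
where the right hand side is evaluated at the solution of $f_0=\dots=f_a=1$.
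\end{prop}
\pf Sequences of edges crossing gap $c$ are enumerated by $(1-f_c)^{-1}$, and subsets $I$ by $e_m$. The weight condition says that every $u_c$ has exponent $b$. The exponent of $x$ is then $(a+1)b$ minus the number of edges. So by Theorem~\ref{thm:floor}, $\mathcal Z_{a,b,m}$ is congruent to the coefficient of $(u_0\cdots u_a)^b$ in
$$
\frac{e_m}{\prod_c(1-f_c)}=\sum_{l_0,\dots,l_a\ge0}e_m\prod_c\frac{(xg_c)^{l_c}}{(1-u_c)^{l_c+1}}.
$$
Modulo $x^N$ the numerators are polynomials of degree at most $2N$, and we may assume $b\ge2N$. For a polynomial $R(t)$ of degree at most $b$, one checks on monomials that the coefficient of $t^b$ in $R/(1-t)^{l+1}$ is the value of $\frac{(-1)^l}{l!}\partial_t^l(Rt^{-b-1})$ at $t=1$. Putting $F=e_m\prod u_c^{-b-1}$, we get in multi-index notation
$$
\mathcal Z_{a,b,m}\equiv\sum_l\frac{(-x)^{|l|}}{l!}\,\partial^l(g^lF)\big|_{u=(1,\dots,1)}.
$$
The Lagrange--Good formula \cite{Good} states that this sum equals $F/\det(\partial f_c/\partial u_{c'})$ evaluated at the solution of $u_c=1-xg_c(u)$.\qed

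\smallskip
The exponential dependence on the width is Liu's linearity theorem \cite{Liu} in this setting. What matters for us is the explicit system of equations, whose limit as $a\to\infty$ we now describe.

Modulo $x^N$, only edges with $j-i\le N$ occur in $f_c$, and the solution is reached after $N$ iterations of $u\mapsto1-xg(u)$. Hence $u_c$ modulo $x^N$ is unaffected by an end of the interval $[0,a]$ which is far from $c$. The same holds for $(\log M)_{cc}$, since $M$ is the identity modulo $x$ and $x^{|c-c'|}$ divides $M_{cc'}$.

Far from both ends, $xu_c$ is therefore given by the translation invariant solution $\rho$ of the equations on the whole line. A gap is crossed by $l$ edges of each length $l$ and weight $w$, so $\rho$ satisfies $\sum_{l,w}lw^2\rho^{lw}=x$. This says that $\rho=q$.

For fixed $j$ and $a\to\infty$, the series $\lambda_j$ converges $q$-adically. {\em From now on $\lambda_j$ denotes this limit.} It satisfies
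$$
\lambda_j\in q^j(1+q\Q[[q]]),\qquad\lim_{j\to\infty}\lambda_{j+1}/\lambda_j=q .
$$
Put $\phi(t)=\sum_{w\ge1} w^2t^w=t(1+t)/(1-t)^3$. The limiting equations are
$$
\sum_{j>c}\lambda_j+\sum_{1\le i\le c<j}\phi(\lambda_j/\lambda_i)=x\qquad(c\ge0).
$$
Take $c=0$, and then subtract consecutive equations using $\phi(1/t)=-\phi(t)$. We obtain
\begin{equation}\label{eq:locus}
\sum_{j\ge1}\lambda_j=DG_2,\qquad\sum_{j\ge1,\ j\ne i}\phi(\lambda_j/\lambda_i)=\lambda_i\quad(i\ge1).
\end{equation}

\begin{prop}\label{prop:lambda}
Equation~\eqref{eq:B2} holds. Moreover,
$$
h_m=e_m(\lambda_1,\lambda_2,\dots),\qquad B_2=\lim_{j\to\infty}\frac{\lambda_j}{q^j},\qquad B_1=\prod_{j\ge1}\frac{(1-q^j)\,q^jB_2}{\lambda_j}.
$$
\end{prop}
\pf The formula for $h_m$ follows from Theorem~\ref{thm:factor} and Proposition~\ref{prop:good} on dividing $\mathcal Z_{a,b,m}$ by $\mathcal Z_{a,b,0}$.

For $\O(a,b)$ we have $\chi(L)=(a+1)(b+1)$ and $LK=-2a-2b$. So for large $a,b$, Theorem~\ref{thm:GYZ} gives
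$$
\frac{\mathcal Z_{a+1,b,0}}{\mathcal Z_{a,b,0}}\equiv(x/q)^{b+1}B_2^{-2},\qquad\frac{\mathcal Z_{a,b+1,0}}{\mathcal Z_{a,b,0}}\equiv(x/q)^{a+1}B_2^{-2}.
$$
We compute both ratios from Proposition~\ref{prop:good}. Let $\Gamma$ be the double sum in \eqref{eq:B2}. By \eqref{eq:M}, far from the ends $M$ is the Toeplitz matrix with symbol
$$
\frac1x\sum_{l,w\ge1}w^3q^{lw}\sum_{|e|<l}(l-|e|)z^e=\frac qx\,\Gamma .
$$
Increasing $a$ by one inserts one factor $q/x$ into $\prod u_c$, and one term $\CT_z\log(q\Gamma/x)$ into $\operatorname{tr}\log M$. So the first ratio is $(x/q)^{b+1}\exp(-\CT_z\log\Gamma)$, which proves \eqref{eq:B2}. The second ratio is $\prod u_c^{-1}$. By the symmetry $c\mapsto a-c$ this is congruent to $(x/q)^{a+1}(\lim\lambda_j/q^j)^{-2}$, which proves the limit formula for $B_2$.

The polygon $Q$ also defines a line bundle on the blow-up of $\P^1\times\P^1$ at a point. This bundle is $\ell$-very ample when all sides of $Q$ have lattice length at least $\ell$ \cite{DR}. Passing to it changes $\chi(L)$, $LK$ and $K^2$ by $-\binom{m+1}2$, $m$ and $-1$. Apply Theorem~\ref{thm:GYZ} with $m$ large in terms of $N$, and $a,b$ larger still. It gives
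$$
q^{-\binom{m+1}2}h_m\equiv B_2^m/B_1 .
$$
On the other hand,
$$
\frac{h_m}{\lambda_1\cdots\lambda_m}=\sum_{\pi_1\ge\dots\ge\pi_m\ge0}\ \prod_{i=1}^m\frac{\lambda_{m+1-i+\pi_i}}{\lambda_{m+1-i}} .
$$
The term indexed by $\pi$ is divisible by $q^{|\pi|}$ and tends to $q^{|\pi|}$ as $m\to\infty$. So the sum tends to $\prod_j(1-q^j)^{-1}$, and the formula for $B_1$ follows.\qed

\section{Computing $H_m$ and $B_1$}\label{sec:kdv}

The second set of equations in \eqref{eq:locus} is a version, with a source term, of the locus equations of Airault, McKean and Moser \cite{AMM} for the poles of a solution of the Korteweg--de Vries equation. This suggests the following construction.

Let $\p(t)=t/(1-t)^2$, so that $\p(1/t)=\p(t)$ and $t\,d\p/dt=\phi$. Put $s_j=D\log\lambda_j\in j+q\Q[[q]]$. Let a prime denote $y\,\partial/\partial y$, and define
$$
U=\frac1y+\sum_{j\ge1}\p(\lambda_jy),\qquad W=\sum_{j\ge1}\frac{s_j\lambda_jy}{1-\lambda_jy},\qquad V=W'=\sum_{j\ge1}s_j\,\p(\lambda_jy).
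$$
These are meromorphic functions of $y$ over the completed algebraic closure of the non-archimedean field $\Q((q))$. They have Laurent expansions on the punctured disc $A_0=\{0<|y|<|q|^{-1}\}$ and on the annuli $A_i=\{|q|^{-i}<|y|<|q|^{-i-1}\}$ for $i\ge1$. On these annuli they and all their derivatives are bounded by $1$.

We use two standard facts about a meromorphic function $f$ whose poles lie among $0$ and the $1/\lambda_i$. First, its constant terms on $A_i$ and $A_{i-1}$ differ by the residue of $f\,dy/y$ at $1/\lambda_i$. Second, if $f$ has no poles and is bounded on $\bigcup_{i\ge1}A_i$, then it is constant.

At the pole $1/\lambda_i$ we substitute $y=e^\xi/\lambda_i$, so that the prime becomes $\partial/\partial\xi$. We write $f_l$ for the coefficient of $\xi^l$ in $f$. For $U$, $V$ and $W$ these coefficients lie in $\Q[[q]]$. Since $\p(e^\xi)=\xi^{-2}-\frac1{12}+\cdots$ is even, \eqref{eq:locus} says that $U_1=0$ at every such pole:
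$$
U=\xi^{-2}+U_0+U_2\xi^2+U_3\xi^3+\cdots.
$$
Call $f=\sum_{l\ge-2}f_l\xi^l$ {\em admissible} if $f_{-1}=0$ and $f_2=U_2f_{-2}$. Let $\LL$ be the Lenard operator
$$\LL f=f'''-8Uf'-4U'f.$$

\begin{lemma}\label{lem:local}
If $f$ is admissible, then $\LL f=\tilde f'$ for an admissible series $\tilde f$ with $\tilde f_{-2}=-4(f_0+2U_0f_{-2})$.
\end{lemma}
\pf We have
$$\LL\xi^l=(l+2)(l-1)(l-4)\xi^{l-3}-\sum_{e\ge0}(8l+4e)U_e\xi^{l+e-1}.$$
Since $U_1=f_{-1}=0$, this gives
$$
\LL f=8(f_0+2U_0f_{-2})\xi^{-3}+8(U_2f_{-2}-f_2)\xi^{-1}+(\LL f)_0-8(U_2f_0+2U_0f_2)\xi+\cdots.
$$
Substitute $f_2=U_2f_{-2}$ and integrate.\qed

\begin{lemma}\label{lem:unique}
A function $f=\sum_{j\ge1}c_j\p(\lambda_jy)$ with $c_j\in\Q[[q]]$ is admissible at every $1/\lambda_i$ if and only if it is a $\Q[[q]]$-multiple of $V$.
\end{lemma}
\pf Put $\psi(t)=t\,d\phi/dt=t+8t^2+\cdots$, so that $\psi(1/t)=\psi(t)$. Admissibility means that
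$$
\sum_{j\ne i}(c_j-c_i)\,\psi(\lambda_j/\lambda_i)=c_i\lambda_i\qquad(i\ge1).
$$
Applying $D$ to \eqref{eq:locus} shows that $c_j=s_j$ is a solution. Dividing the equations by $q$ and reducing modulo $q$ gives $c_{i+1}-2c_i+c_{i-1}=0$, where $c_0=0$. So a solution with $c_1=0$ is divisible by $q$. Repeating the argument shows that it is zero. Since $s_1$ is a unit, the lemma follows.\qed

\smallskip
We also need the expansions at distant poles. Put $\kappa=D\log B_2$ and $\nu=i+\kappa$. If $i$ is large and $|e|\le N$, then $\lambda_{i+e}/(q^e\lambda_i)\equiv1$ and $s_{i+e}\equiv\nu+e$ by Proposition~\ref{prop:lambda}. Hence at $1/\lambda_i$
\begin{equation}\label{eq:far}
U\equiv\mathsf P,\qquad V\equiv\nu\,\mathsf P+\mathsf R,
\end{equation}
where
\begin{align*}
\mathsf P&=\sum_{l\in\mathbf Z}\p(q^le^\xi)=\xi^{-2}+2G_2+G_4\xi^2+\tfrac1{12}G_6\xi^4+\cdots,\\
\mathsf R&=\sum_{l\in\mathbf Z}l\,\p(q^le^\xi)=2\,DG_2\,\xi+\cdots.
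\end{align*}
Here $G_4=\frac1{240}+\sum w^3q^{lw}$ and $G_6=-\frac1{504}+\sum w^5q^{lw}$. The series $\mathsf P$ is even and equals the Weierstrass function plus $2G_2$. The series $\mathsf R$ is odd.

\begin{prop}
We have
\begin{gather}
\LL V=-24G_2V'-4D^2G_2,\label{eq:linear}\\
VV''-\tfrac12(V')^2-4UV^2+12G_2V^2=-4D^2G_2\cdot W.\label{eq:quadratic}
\end{gather}
\end{prop}
\pf The function $V$ is admissible at every $1/\lambda_i$. Let $c_i$ be the value of $-4(V_0+2U_0V_{-2})$ at that pole, and put $f=\sum c_j\p(\lambda_jy)$. By Lemma~\ref{lem:local}, $\LL V-f'$ is regular at every $1/\lambda_i$. Near $y=0$ we have $V=D^2G_2\,y+O(y^2)$ by \eqref{eq:locus}, so $\LL V-f'$ is regular there with value $-4D^2G_2$. Being bounded on the annuli, it is constant.

Thus at each pole $f$ differs from the admissible series of Lemma~\ref{lem:local} by a linear function of $\xi$, so $f$ is admissible. By Lemma~\ref{lem:unique}, $f=\epsilon V$ for some $\epsilon\in\Q[[q]]$. At a distant pole, \eqref{eq:far} gives $c_i\equiv-24G_2\nu$ and $s_i\equiv\nu$. As $\nu$ is a unit and $N$ is arbitrary, $\epsilon=-24G_2$. This proves \eqref{eq:linear}.

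Multiplying \eqref{eq:linear} by $V$ shows that the two sides of \eqref{eq:quadratic} have the same derivative. Both vanish at $y=0$.\qed

\medskip
\noindent{\sc Proof that $h_m=H_m$:}
Let $\hat P_j=\sum_i\lambda_i^j$. On $A_0$ we have
\begin{equation}\label{eq:A0}
U=y^{-1}+\sum_{j\ge1}j\hat P_jy^j,\qquad V=\sum_{j\ge1}D\hat P_j\,y^j.
\end{equation}
For $j\ge1$, the coefficient of $y^j$ in \eqref{eq:linear} is
$$
j^3D\hat P_j-(8j+4)D\hat P_{j+1}-4\sum_{i=1}^{j-1}i(2j-i)\hat P_i\,D\hat P_{j-i}=-24jG_2\,D\hat P_j .
$$
This is \eqref{eq:rec}. Since $\hat P_1=DG_2$ and no $\hat P_j$ has a constant term, $\hat P_j=P_j$. Proposition~\ref{prop:lambda} and Newton's identities now give $h_m=H_m$.\qed

\medskip
\noindent{\sc Proof of Equation \eqref{eq:B1}:}
We take the coefficient of $\xi^0$ in \eqref{eq:quadratic} at a distant pole, using \eqref{eq:far}. On the left, the terms linear in $\nu$ are odd in $\xi$. The terms free of $\nu$ contribute $-2(DG_2)^2-16(DG_2)^2$. The coefficient of $\nu^2$ is
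$$
16G_2^3-20G_2G_4+\tfrac76G_6=2D^2G_2,
$$
by Ramanujan's identities $DG_2=-2G_2^2+\frac56G_4$ and $DG_4=-8G_2G_4+\frac7{10}G_6$. Hence
\begin{equation}\label{eq:W0}
2\nu^2D^2G_2-18(DG_2)^2\equiv-4D^2G_2\cdot W_0 .
\end{equation}

Put $G=G_2+\frac1{24}=\sum_{l\ge1}lq^l/(1-q^l)$. Separating the terms with $j<i$, $j=i$ and $j>i$ in $W$ gives
$$
W_0\equiv-\sum_{j<i}s_j-\frac{s_i}2+\sum_{l\ge1}\bigl((\nu+l)-(\nu-l)\bigr)\frac{q^l}{1-q^l}\equiv-\sum_{j\le i}s_j+\frac\nu2+2G .
$$
The logarithmic derivative of the product formula for $B_1$ gives
$$
\sum_{j\le i}s_j\equiv\binom{i+1}2+i\kappa-G-D\log B_1 .
$$
Therefore $W_0\equiv-\frac12\nu^2+\frac12(\kappa^2+\kappa)+3G+D\log B_1$. The terms in $\nu^2$ cancel from \eqref{eq:W0}. Since $N$ is arbitrary, we are left with
$$
D\log B_1=\frac{9(DG_2)^2}{2D^2G_2}-3G-\frac12(\kappa^2+\kappa),
$$
which is \eqref{eq:B1}. This completes the proof of Theorem~\ref{thm:all}.\qed

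\begin{prop}\label{prop:qmod}
Each $P_j$ is a sum of quasi-modular forms of weight at most $2j+2$, and each $H_m$ is such a sum of weight at most $4m$. The quotients $DH_m/D^2G_2$ also lie in the ring of quasi-modular forms.
\end{prop}
\pf Give $U$ weight 2 and the prime weight 1. The Gelfand--Dickey polynomials \cite{Di} are the differential polynomials $R_j$ in $U$, homogeneous of weight $2j$, with $R_0=1$ and $R_{j+1}'=\LL R_j$. The coefficient $\gamma_j$ of $U^j$ in $R_j$ satisfies $(j+1)\gamma_{j+1}=-(8j+4)\gamma_j$, so it is non-zero.

By Lemma~\ref{lem:local} and induction, every $R_j(U)$ is admissible at every $1/\lambda_i$, and so has no residue there. Thus the constant term of $R_{j+1}(U)$ is the same on all the $A_i$. Letting $i\to\infty$, it equals the constant term of $R_{j+1}(\mathsf P)$ as a Laurent series in $t=e^\xi$ on $1<|t|<|q|^{-1}$.

This last function is elliptic with poles only at the lattice points, so it has the form $c+\sum_{l\ge0}c_l\mathsf P^{(l)}$. Comparing expansions in $\xi$ shows that $c$ is quasi-modular of weight $2j+2$. The $\mathsf P^{(l)}$ have constant term zero on the annulus. So the constant term of $R_{j+1}(U)$ on $A_0$ is $c$.

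By \eqref{eq:A0}, this constant term is also a polynomial over $\Q$ in the $P_l$. A monomial $\prod P_{l_e}$ in it requires $\sum l_e$ factors $y^{-1}$, so $\sum(l_e+1)\le j+1$. The series $P_j$ occurs only in the term $\gamma_{j+1}(j+1)jP_j$. Induction on $j$ gives the claim for $P_j$, and \eqref{eq:H} gives it for $H_m$. Finally, induction with \eqref{eq:rec} shows that $DP_j/D^2G_2$ is quasi-modular, and hence so is $DH_m/D^2G_2$.\qed

\section{The invariants of Abelian surfaces}\label{sec:abelian}

Let $\pi:\tilde X\to X$ be the blow-up at $p_1,\dots,p_r$, with exceptional curves $E_i$. The space of genus $g$ stable maps in the class $C-\sum m_iE_i$ has a reduced virtual class of dimension $g-|\m|$. This is the virtual class for a one parameter family of surfaces transverse to the locus where $C$ is algebraic \cite{KT}. Such a family plays the role of the twistor family of \cite{BL}.

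Let $\Psi$ send a stable map to the line bundle of its image divisor in $X$. For $\alpha\in H^{2e}(\pic^C(X))$, let $\langle\alpha\rangle_d$ be the reduced invariant of genus $k+|\m|+e$ with $k$ point insertions and the insertion $\Psi^*\alpha$. We define
$$
N_d(k,\m)=\langle1\rangle_d,\qquad N^{FLS}_d(k,\m)=\langle\text{point}\rangle_d .
$$
Pairs $(X,C)$ with the same $d$ are deformation equivalent \cite[\S1.2]{BOPY}, so these numbers depend only on $d$, $k$ and $\m$. We first show that they factor, and then identify the factors.

\begin{prop}\label{prop:degen}
There are series $K_m\in\Q[[q]]$ such that the two formulas of Theorem~\ref{thm:main} hold with $K_m$ in place of $H_m$.
\end{prop}
\pf Let $F$ be an elliptic curve. Let $\mathcal S\to T$ be a family of elliptic curves over a smooth curve, with non-zero Kodaira--Spencer class at $0$ and with fiber $\Sigma\cong F$ there. Take $X=\Sigma\times F$, and let $C$ be the diagonal plus $d$ fibers of $X\to\Sigma$. Then $\mathcal S\times F$ is a transverse family.

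After a shear of $X$ we have $C=\Sigma+dF$. Every effective divisor in this class consists of a section $\Sigma\times\{f\}$ and $d$ fibers. We have $\pic^C(X)=\pic^d(\Sigma)\times F$, and the second component of $\Psi$ is $f$. Let $\omega_\Sigma$ and $\omega_F$ be the point classes of the two factors, and write $\langle\alpha\rangle=\sum_d\langle\alpha\rangle_dq^d$.

Shrinking $T$ if necessary, degenerate $\mathcal S$ to the normal cone of $k+r$ disjoint sections. This attaches $k+r$ copies of $\P^1\times F$ to $X$. We specialize one point condition or one center of blow-up to each copy. Now apply the degeneration formula \cite{Li}, with obstruction theories relative to $T$. The attached surfaces form constant families, so they carry ordinary virtual classes, while $X$ carries the reduced class. (This is the form of the degeneration formula used in \cite{MPT} and \cite[\S3]{BOPY}.) Each piece of a stable map is connected, and meets each adjacent gluing divisor once.

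On the blow-up of $\P^1\times F$, the space of relative maps of genus $g'$ and class $\P^1+d'F-mE$ has virtual dimension $g'-m+1$. Push its virtual class forward to the gluing divisor $F$, and sum over $g'$ and $d'$ with weight $q^{d'}$. The result has the form $K_m+K_m^\circ\omega_F$, where the two terms come from $g'=m$ and $g'=m-1$. Similarly, a point condition gives a class $K_\bullet+K_\bullet^\circ\omega_F$.

On $X$, all the relative evaluation maps equal $f$. The degeneration formula therefore reads
$$
\langle\alpha\rangle=\mathsf M\bigl(\alpha\cdot(\Pi+\Pi^\circ\omega_F)\bigr),\qquad\Pi+\Pi^\circ\omega_F=(K_\bullet+K_\bullet^\circ\omega_F)^k\prod_i(K_{m_i}+K^\circ_{m_i}\omega_F),
$$
where $\mathsf M(\alpha)$ is the series of relative invariants of $X$ with insertion $\Psi^*\alpha$.

A copy of $\P^1\times F$ carrying no condition contributes $1$. So $\mathsf M(\alpha)$ is the value of $\langle\alpha\rangle$ for $k=r=0$. There are no maps of genus 0, and the only maps of genus 1 are the sections, with $d=0$. Together with the genus 2 case of \cite{BL}, this gives
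$$
\mathsf M(1)=\mathsf M(\omega_\Sigma)=0,\qquad\mathsf M(\omega_F)=1,\qquad\mathsf M(\omega_\Sigma\omega_F)=D^2G_2 .
$$
Hence
$$
\langle1\rangle=\Pi^\circ,\quad\langle\omega_F\rangle=\Pi,\quad\langle\omega_\Sigma\rangle=\Pi^\circ D^2G_2,\quad\langle\omega_\Sigma\omega_F\rangle=\Pi\,D^2G_2 .
$$
The genus 3 case of \cite{BL} gives $K_\bullet=DG_2$, and the formula for $N^{FLS}$ follows.

For $d>0$, the functional $\langle\,\cdot\,\rangle_d$ on $H^2(\pic^C(X))$ is a class in $H_2(\pic^C(X))=H^2(X)$. It stays algebraic under all deformations of $(X,C)$, so it is a multiple of $C$. This says that $\langle\omega_\Sigma\rangle_d=d\langle\omega_F\rangle_d$, and for $d=0$ both sides vanish. Thus $\Pi^\circ D^2G_2=D\Pi$, which is the formula for $N$.\qed

\begin{lemma}\label{lem:count}
Fix $m\ge1$ and an integer $n$, and put $k=d-1-\binom{m+1}2-n$. Suppose that the N\'eron--Severi group of $X$ is generated by an ample bundle $L$ with $L^2=2d$. If $d$ is large, then $N^{FLS}_d(k,(m))=t_n(X,L;(m))$, where $t_n=0$ for $n<0$.
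\end{lemma}
\pf All members of $|L|$ are integral, and $L$ is $\ell$-very ample for $d\ge2\ell+3$ \cite{BS}. The $k$ generic points cut out a $\P^n\subset|L-mp|$. This is empty if $n<0$, so assume $n\ge0$. The genus of our stable maps is $g=d+1-\binom m2-n$.

Let $\mathcal W$ be a component of the locus of curves in $|L|$ with multiplicity $m'\ge m$ at $p$ and geometric genus $g'\le g$. Suppose that $\mathcal W$ meets the $\P^n$. Then it has codimension at most $n$ in $|L-mp|$. Let $\tilde C$ be the strict transform of a generic member. Its conductor ideal $\mathfrak a\subset\O_{\tilde X}$ has colength $d+1-\binom{m'}2-g'$. By \cite{DH}, tangent vectors to $\mathcal W$ lie in the equisingular ideal of $\tilde C$. That ideal is contained in $\mathfrak a$, and the inclusion is strict at every singularity other than a node.

The sheaf $\mathfrak a(-m'E)$ contains $\O(-\tilde C-m'E)=\pi^*L^{-1}$, and the quotient is supported on $\tilde C$, which is finite over $X$. Hence $R^1\pi_*(\mathfrak a(-m'E))=0$, and $\mathfrak a(-m'E)$ is generated by its direct image $\mathfrak b\subset\O_X$. By the vanishing, the colength of $\mathfrak b$ in $\mathfrak m_p^m$ is
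$$
\binom{m'+1}2-\binom{m+1}2+d+1-\binom{m'}2-g'=n+(m'-m)+(g-g').
$$
An ideal of colength greater than $n$ in $\mathfrak m_p^m$ imposes more than $n$ conditions on $|L-mp|$, because $L$ is sufficiently ample. Hence $m'=m$ and $g'=g$.

Since $\mathfrak b$ generates $\mathfrak a(-mE)$, the same argument shows that the tangent vectors do not all lie in an ideal smaller than $\mathfrak a$. So $\tilde C$ is nodal. It has no node on $E$, because keeping a node on $E$ is a non-trivial condition on $\mathfrak a/\mathfrak a^2$.

It follows that the stable maps satisfying our constraints are exactly the normalizations of the curves counted in Lemma~\ref{lem:enum}. They are immersions without automorphisms. Their first order deformations satisfying the constraints inject into the space of tangent vectors to $\P^n$ which vanish at the nodes. This space is zero by transversality, so each map contributes $1$.\qed

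\medskip
\noindent{\sc Proof of Theorem \ref{thm:main}:}
By Propositions~\ref{prop:qmod} and~\ref{prop:degen}, it remains to show that $K_m=H_m$. Suppose instead that $K_m-H_m$ has leading term $cq^j$ with $c\ne0$. Take $d$ large and $k=d-1-j$. Lemma~\ref{lem:count}, Proposition~\ref{prop:degen} and Theorem~\ref{thm:all} show that the coefficient of $q^d$ in
$$(DG_2)^k\,(K_m-H_m)\,D^2G_2$$
vanishes. But this coefficient is $c$.\qed

\appendix
\section{Proof of Theorem \ref{thm:factor}}

We use a Chern--Weil version of the inclusion--exclusion over set partitions in \cite{Re}. It suffices to consider sets $J$ of bounded size.

Choose disjoint coordinate balls around the $p_i$, trivializations of $L$ on them, and a Riemannian metric on $S$ which is Euclidean on slightly smaller balls. Choose Hermitian metrics on the tautological bundles of $L$ over the Hilbert schemes of points of $S$. We require that, for subschemes supported in one of the smaller balls, they agree with metrics fixed once and for all for $\mathbf C^2$. They induce metrics $\eta^0_J$ on the bundles $\V_J$.

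Let $\varepsilon$ be small. For labels $i\ne j$, let $\chi_{ij}\in[0,1]$ be a fixed smooth function of the distance from $x_i$ to $x_j$, equal to $1$ near distance $0$ and to $0$ beyond distance $\varepsilon$. Define
$$
\eta_J=\sum_{\mathcal G}\ \prod_{ij\in\mathcal G}\chi_{ij}\prod_{ij\notin\mathcal G}(1-\chi_{ij})\bigoplus_{J'\in\pi_0(\mathcal G)}\eta^0_{J'},
$$
where $\mathcal G$ runs over the simple graphs with vertex set $J$. On the support of the weight of $\mathcal G$, points in different components of $\mathcal G$ are distinct, so $\V_J=\bigoplus\V_{J'}$ there. The weights sum to $1$. Hence $\eta_J$ is a smooth metric on the pullback of $\V_J$ to a resolution of $Y_J$. Its total Chern form $c_J$ is thus integrable over the space of configurations of distinct points, with integral $\int_{Y_J}c(\V_J)$.

Define forms $\theta_J$ recursively by
$$
c_J=\sum_{\text{partitions }\mathcal P\text{ of }J}\ \prod_{J'\in\mathcal P}\theta_{J'} .
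$$
Suppose that $J=J_1\sqcup J_2$ with both parts non-empty, and that all distances between $J_1$ and $J_2$ exceed $\varepsilon$. Then $\eta_{J'}=\eta_{J'\cap J_1}\oplus\eta_{J'\cap J_2}$ for every $J'\subset J$. So the Chern forms factor, and by induction $\theta_J=0$ on this open set.

Consequently, for $\varepsilon$ small, $\theta_J=0$ whenever $J$ contains two of the $p_i$. If $J$ consists of $p_i$ and $l$ free labels, then $\theta_J$ is supported on configurations in the small ball around $p_i$, where all our choices are standard. Since any two surfaces can be treated with the same $\varepsilon$, its integral $a_l(m_i)$ does not depend on $(S,L,p_i)$.

Let $b_l$ be the integral of $\theta_J$ when $J$ consists of $l$ free labels. Fubini's theorem and the exponential formula give
$$
\mathcal Z(S,L;\m)=\exp\Bigl(\sum_{l\ge1}b_l\frac{x^l}{l!}\Bigr)\prod_{i=1}^r\Bigl(x^{\binom{m_i+1}2}\sum_{l\ge0}a_l(m_i)\frac{x^l}{l!}\Bigr).
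$$
The case $r=0$ identifies the exponential with $\mathcal Z(S,L)$. The case $r=1$ shows that $a_l(m)$ does not depend on $\varepsilon$ or on the bound for $|J|$. The remaining factors are the required series $h_{m_i}$.\qed

\end{document}
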